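\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Rook idempotents and chain conditions]{Rook idempotents and chain
conditions for permutation modules of oligomorphic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, permutation modules have finite length for
every oligomorphic group which weakly eliminates imaginaries and has a
distributive lattice of closed sets. This covers free amalgamation classes
of all arities. We also construct oligomorphic groups whose natural
permutation module is not Noetherian over any field, answering a question
of Camina and Evans.
\end{abstract}
\maketitle

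\section{Introduction and description of results}\label{s1}

Let $G$ be a group of permutations of an infinite set $M$ and let $\F$ be a
field. The space $\F[M]$ with basis $M$ is a $G$-module, and so is each
tensor power $\F[M]^{\otimes k}=\F[M^k]$. The group $G$ is called
{\em oligomorphic} if it has finitely many orbits on $M^k$ for every $k$.
The basic examples are the automorphism groups of countable
$\omega$-categorical structures. For such a group the module $\F[M^k]$ is
finitely generated and has a finite dimensional centralizer algebra.
Moreover, by \cite{Ts}, the Hilbert space $\ell^2(M^k)$ is a finite sum of
irreducible representations. The module $\F[M^k]$ itself is usually not
semisimple, and its submodules are much less understood.

Camina and Evans \cite{CE} asked whether $\F[M^k]$ always satisfies the
ascending chain condition on submodules; see \cite{Ev2} for a recent
account. The stronger property of having finite length became prominent
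through \cite{BFKM}, where it is used to decide equivalence of weighted
register automata. Finite length holds over every field for $\Sym(M)$ and
for $\mathrm{Aut}(\mathbb{Q},<)$, see \cite{Gr,BFKM}. It fails in
characteristic two for the general linear group of an infinite vector space
over $\mathbb{F}_2$, see \cite{AZ,BFKM}, but the ascending chain condition
survives in that case by \cite{PS,SS}. Whether finite length can fail in
characteristic zero was left open.

The most general positive results known to us are those of Yang,
Boja\'nczyk and Klin \cite{YBK}. They prove finite length in characteristic
zero for structures which are approximated by finite substructures with few
orbits. Over any field, they prove it for free amalgamation classes, with or
without a generic order, in a finite language of {\em unary and binary}
relations. For Ramsey structures, \cite{Ev2} gives a procedure for deciding
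membership in a submodule.

In this paper we answer the question of Camina and Evans, and we establish
finite length for a much wider class of groups. The method for the latter
comes from the Schur-Weyl dualities of Kudryavtseva and Mazorchuk \cite{KM}.
There the symmetric group acting on a tensor power is enlarged to the rook
monoid by adjoining the idempotents $\varepsilon_a$ which kill all basis
tensors containing the letter $a$. The enlarged action is semisimple and its
centralizer is much smaller. The M\"obius basis of an inverse semigroup
algebra (\cite{St}, \cite[Section~4]{KM}) splits it along the idempotents
$\prod_{a\in A}(1-\varepsilon_a)$. For infinite $M$ the operators
$\varepsilon_a$ still act on $\F[M^k]$, but they do not preserve
$G$-submodules. Our main observation is that
$\prod_{a\in A}(1-\varepsilon_a)$ nevertheless survives as an exact functor
on $G$-modules. This is shown in Section~\ref{s2}, under two assumptions:
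weak elimination of imaginaries, and distributivity of the lattice of
algebraically closed sets.

In Section~\ref{s3} we deduce that under these assumptions $\F[M^k]$ has
finite length for every $k$ and every $\F$, and we classify the simple
modules. No Ramsey property, finite approximation or bound on arities is
needed. In Section~\ref{s4} we check the assumptions for all
$\omega$-categorical free amalgamation classes, ordered or not, and for the
generic partial order and the generic tournament.

In Section~\ref{s5} we show that some assumption is necessary. For every $k$
we construct a $k$-transitive oligomorphic group such that, over every
field, $\F[M]$ contains an infinite direct sum of non-zero submodules. So
the question of Camina and Evans has a negative answer, and finite length
can fail in characteristic zero. This example uses relations of unbounded
arity. We do not settle the remaining question from \cite{Ev2}, whether
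finite length holds for {\em all} homogeneous structures in a finite
relational language.

Several ingredients have precedents. Alternating sums of the form
$\prod_i(1-g_i)v$ are used in \cite{BFKM,YBK}, and our functors are
relatives of the cross-effects of \cite{EM}. The construction in
Section~\ref{s5} is an instance of Hrushovski's predimension method
\cite{Hr,Ev1}. Our contribution there is the choice of the predimension.

For a finite $A\subset M$ we write $G_A$ for the pointwise stabilizer of
$A$. A $G$-set or a $G$-module is {\em smooth} if each of its elements is
fixed by some $G_A$. All modules below are smooth and defined over $\F$.

\section{Rook idempotents for oligomorphic groups}\label{s2}

Let $G$ be oligomorphic on $M$. Each orbit in a smooth $G$-set is a quotient
of an orbit in some $M^n$. Hence a finite product of smooth $G$-sets with
finitely many orbits again has finitely many orbits.

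The {\em closure} $\overline{A}$ of a finite set $A\subset M$ is the union
of all finite orbits of $G_A$. It is finite. As $G_{\overline{A}}$ has
finite index in $G_A$, it equals its own closure. By a {\em closed set} we
always mean a finite set $A$ with $\overline{A}=A$. Thus a point outside a
closed set $T$ has an infinite $G_T$-orbit. Closed sets form a lattice with
meet $A\cap B$ and join $A\vee B=\overline{A\cup B}$. In this section and in
Theorem~\ref{thm2} we assume the following:
\begin{itemize}
\item[(D)] the lattice of closed sets is distributive;
\item[(W)] for all closed $A$ and $B$, the groups $G_A$ and $G_B$ generate
$G_{A\cap B}$.
\end{itemize}
Condition (W) is the group-theoretic form of weak elimination of
imaginaries. Condition (D) holds, for example, if all finite sets are
closed.

By (W), if a subgroup $H\leq G$ contains some $G_A$, then there is a least
closed set $T$ with $G_T\leq H$. When $H$ is the stabilizer of a vector $v$
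in some module, we denote this set by $\supp v$. We have
\begin{displaymath}
\supp(gv)=g\supp v,\qquad \supp(v+w)\subset\supp v\vee\supp w,
\end{displaymath}
and homomorphisms do not increase supports.

Call a closed set $P$ {\em prime} if it is not the least closed set and is
not the join of two strictly smaller closed sets. Every closed set is the
join of the primes it contains. By (D), a prime contained in $S\vee T$ is
contained in $S$ or in $T$. Therefore, for every module $V$,
\begin{displaymath}
V(P)=\{v\in V\,:\,P\not\subset\supp v\}
\end{displaymath}
is a subspace, and $V(P')\subset V(P)$ for primes $P'\subset P$. For a
closed set $A$ put
\begin{displaymath}
N_A(V)=\sum_{P\subset A,\ P\text{ prime}}V(P),\qquad
\Phi_A(V)=V/N_A(V).
\end{displaymath}
Thus $N_A(V)$ is spanned by the vectors whose support does not contain $A$,
and $\Phi_A$ is a functor from modules to vector spaces. The setwise
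stabilizer of $A$ acts on $\Phi_A(V)$.

To see the connection with \cite{KM}, suppose that all finite sets are
closed and $V=\F[M^k]$. Then the primes are the singletons, $V(\{a\})$ is
the image of $\varepsilon_a$, and $N_A(V)$ is the kernel of
$\prod_{a\in A}(1-\varepsilon_a)$. So $\Phi_A(V)$ can be identified with the
image of this idempotent.

The {\em degree} $\deg V$ is the supremum of $|A|$ over all closed $A$ with
$\Phi_A(V)\neq 0$, and we set $\deg 0=-1$. For the least closed set $A$ we
have $\Phi_A(V)=V$, so non-zero modules have non-negative degree. A
{\em standard module of level $d$} is a module
\begin{displaymath}
I=\bigoplus_{A\text{ closed},\ |A|=d}U_A
\end{displaymath}
in which each $U_A$ is finite dimensional, $gU_A=U_{gA}$ for all $g\in G$,
and $G_A$ acts trivially on $U_A$. It is finitely generated, since $G$ has
finitely many orbits on $d$-element sets.

\begin{theorem}\label{thm1}
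Let $V$ be a module and let $A$ be a closed set.
\begin{enumerate}[(i)]
\item\label{thm1.1} Let $r$ be the number of maximal primes in $A$. Let
$y\in N_A(V)$, let $w\in V$, and let $W$ be the submodule generated by $w$.
Then there are $g_1,\dots,g_r\in G$ such that $e=(1-g_1)\cdots(1-g_r)$
satisfies $ey=0$ and $w-ew\in N_A(W)$.
\item\label{thm1.2} The functor $\Phi_A$ is exact.
\item\label{thm1.3} If $V$ is finitely generated, then $\deg V$ is finite.
If, moreover, $|A|=\deg V$, then $\Phi_A(V)$ is finite dimensional and $G_A$
acts on it trivially.
\item\label{thm1.4} A standard module $I$ of level $d$ has degree at most
$d$. If $|A|=d$, then $N_A(I)=\bigoplus_{B\neq A}U_B$, so that
$\Phi_A(I)=U_A$.
\item\label{thm1.5} If $V\neq0$ is finitely generated of degree $d$, then
there is a homomorphism $\sigma$ from $V$ to a standard module of level $d$
whose kernel and cokernel have degree less than $d$.
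\end{enumerate}
\end{theorem}

\begin{proof}
To prove \eqref{thm1.1} we show the following by induction on $r$. If
$P_1,\dots,P_r$ are pairwise incomparable primes and $y=y_1+\dots+y_r$ with
$y_i\in V(P_i)$, then there is $e$ of the stated form with $ey=0$ and
$w-ew\in\sum_iW(P_i)$. For $r=0$ take $e=1$. For $r>0$ set
\begin{displaymath}
T=\supp y_r\vee P_1\vee\dots\vee P_{r-1}.
\end{displaymath}
By (D) we have $P_r\not\subset T$. Choose $a\in P_r\setminus T$. Its
$G_T$-orbit is infinite, so there is $g_r\in G_T$ with
$g_r^{-1}a\notin\supp w$. Then $g_rw\in W(P_r)$ and $g_ry_r=y_r$. For $i<r$
the element $g_r$ fixes $P_i$, and hence $(1-g_r)y_i\in V(P_i)$. We apply
the induction hypothesis to
\begin{displaymath}
y'=(1-g_r)y=\sum_{i<r}(1-g_r)y_i\quad\text{and}\quad w'=(1-g_r)w\in W
\end{displaymath}
and obtain an element $e'$. Then $e=e'(1-g_r)$ annihilates $y$, and
$w-ew=g_rw+(w'-e'w')$ lies in $\sum_iW(P_i)$. This proves \eqref{thm1.1}.

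Let $0\to W\to V\to Q\to0$ be exact. Taking $y=w$ in \eqref{thm1.1} gives
\begin{equation}\label{eq1}
W\cap N_A(V)=N_A(W).
\end{equation}
Next let $P$ be prime, let $q\in Q(P)$, and let $v\in V$ be a lift of $q$.
Choose $a\in P\setminus\supp q$, and then $g\in G_{\supp q}$ with
$g^{-1}a\notin\supp v$. The vector $gv$ is again a lift of $q$, and it lies
in $V(P)$. Hence $N_A(V)$ maps onto $N_A(Q)$. Together with \eqref{eq1} this
shows that $N_A$ is exact, and \eqref{thm1.2} follows.

Now let $V$ be finitely generated, and let $X$ be the set of all translates
of the generators. The supports of elements of $X$ have bounded size. If
$|A|$ exceeds this bound, then $X\subset N_A(V)$. So $\deg V$ is finite.

Assume that $|A|=\deg V$. Let $u\in\Phi_A(V)$ and let $H$ be the stabilizer
of $u$ in $G_A$. For every representative $v\in V$ of $u$ we have
$G_{A\vee\supp v}\leq H$. Let $T$ be the least closed set with $G_T\leq H$.
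Suppose that $T\not\subset A$, and choose a prime $P\subset T$ with
$P\not\subset A$. The set $B=A\vee P$ is larger than $A$, and each prime in
$B$ lies in $A$ or in $P$. Therefore
\begin{displaymath}
V=N_B(V)=N_A(V)+V(P).
\end{displaymath}
So $u$ has a representative $v\in V(P)$. But then
$P\subset T\subset A\vee\supp v$, which contradicts (D). Hence $T\subset A$,
that is, $G_A$ fixes $u$. Finally, $\Phi_A(V)$ is spanned by the image of
$X$, and $G_A$ has finitely many orbits on $X$. This proves \eqref{thm1.3}.

In a standard module, every vector of $U_B$ has support contained in $B$.
So $U_B\subset N_A(I)$ whenever $A\not\subset B$. On the other hand, for
$v\in I$ the group $G_{\supp v}$ permutes the finitely many sets $B$ at
which $v$ has a non-zero component. All these sets are therefore contained
in $\supp v$. Thus, for $|A|=d$, the vectors of $N_A(I)$ have zero
$A$-component. This gives \eqref{thm1.4}.

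For \eqref{thm1.5} put $U_A=\Phi_A(V)$ for all closed $A$ of size $d$. By
\eqref{thm1.3}, the sum $I$ of these spaces is a standard module of level
$d$. Define
\begin{displaymath}
\sigma:V\to I,\qquad \sigma(v)=\sum_{|A|=d}\bigl(v+N_A(V)\bigr).
\end{displaymath}
Only the sets $A\subset\supp v$ contribute, so the sum is finite. The map
$\sigma$ commutes with $G$. By \eqref{thm1.4}, $\Phi_A(\sigma)$ is an
isomorphism whenever $|A|\geq d$. By \eqref{thm1.2}, all these functors
$\Phi_A$ annihilate the kernel and the cokernel of $\sigma$.
\end{proof}

\section{Finite length in the distributive case}\label{s3}

Theorem~\ref{thm1}\eqref{thm1.5} suggests an induction on the degree. The
obstacle is that the kernel of $\sigma$ is not known to be finitely
generated. We therefore carry a stronger property through the induction. It
is defined in terms of linear maps which need not commute with $G$.

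Let $V$ be a module with a fixed finite set of generators, and let $X_V$ be
the set of their translates. The {\em weight} of $v\in V$ is the least
number of elements of $X_V$ which span a subspace containing $v$. Since $G$
has finitely many orbits on $X_V^c$, we have the following property.
\begin{itemize}
\item[($*$)] For each $c$ there are finite dimensional subspaces
$E_1,\dots,E_m$ of $V$ such that every vector of weight at most $c$ lies in
$gE_i$ for some $g\in G$ and some $i$.
\end{itemize}

A linear map $V\to V'$ of finitely generated modules is {\em bounded} if the
images of the elements of $X_V$ have bounded weight. Such a map increases
weights at most by a constant factor. Homomorphisms are bounded, and so are
sums and compositions of bounded maps. In particular, the notion does not
depend on the chosen generators.

We call a finitely generated module $V$ {\em tame} if there exist a smooth
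$G$-set $Y$ with finitely many orbits and bounded linear maps
\begin{displaymath}
\alpha:V\to\F[Y],\qquad\beta:\F[Y]\to V
\end{displaymath}
such that $\beta\alpha=\mathrm{id}_V$. A direct sum of two tame modules is
tame.

Standard modules are tame. Indeed, let $Y$ consist of $\dim U_A$ copies of
the orbit of $A$, for each orbit of closed sets $A$ of size $d$. A choice of
a basis in every $U_A$ gives a linear isomorphism $I\to\F[Y]$. Both this map
and its inverse are bounded, because the vectors of $\bigcup_AU_A$ have
bounded weight and the spaces $U_A$ have bounded dimension.

\begin{proposition}\label{prop1}
Let $0\to K\to V\xrightarrow{\pi}Q\to0$ be an exact sequence in which $V$ is
finitely generated and $Q$ is tame.
\begin{enumerate}[(i)]
\item\label{prop1.1} The module $K$ is finitely generated.
\item\label{prop1.2} The module $K$ is tame if and only if $V$ is tame.
\end{enumerate}
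\end{proposition}

\begin{proof}
Generate $Q$ by the images of the generators of $V$. Then every vector of
$Q$ has a lift to $V$ of no greater weight. Let $Y$, $\alpha$ and $\beta$
witness that $Q$ is tame. Choosing such a lift of $\beta(y)$ for each
$y\in Y$, we get a bounded map $\tilde\beta:\F[Y]\to V$ with
$\pi\tilde\beta=\beta$. So $s=\tilde\beta\alpha$ is a bounded linear section
of $\pi$, and $p=\mathrm{id}_V-s\pi$ is a bounded projection of $V$ onto
$K$.

The vectors $p(x)$, $x\in X_V$, span $K$ and have weight at most some $c$ in
$V$. Take $E_1,\dots,E_m$ as in ($*$). Each $p(x)$ lies in a subspace
$K\cap gE_i=g(K\cap E_i)$. Hence bases of the spaces $K\cap E_i$ generate
$K$, which proves \eqref{prop1.1}.

With respect to these generators of $K$, each $p(x)$ has weight at most
$\max_i\dim E_i$. So $p$ is also bounded as a map $V\to K$. Thus
$(p,\pi):V\to K\oplus Q$ is a bounded linear isomorphism with the bounded
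inverse $(z,q)\mapsto z+s(q)$. If $K$ is tame, then so is $K\oplus Q$, and
hence so is $V$. If $V$ is tame, then composing its two maps with the
inclusion $K\to V$ and with $p$ shows that $K$ is tame. This proves
\eqref{prop1.2}.
\end{proof}

For a closed set $A$ let $\Gamma_A$ be the finite group of permutations of
$A$ induced by its setwise stabilizer. For a finite dimensional
$\F\Gamma_A$-module $U$ let $I(A,U)$ be the corresponding induced
$G$-module. It is standard of level $|A|$, with $U_A=U$, and with $U_B=0$
for $B$ outside the orbit of $A$.

\begin{theorem}\label{thm2}
Let $G$ be an oligomorphic group satisfying {\rm(D)} and {\rm(W)}, and let
$\F$ be any field.
\begin{enumerate}[(i)]
\item\label{thm2.1} Every finitely generated module is tame.
\item\label{thm2.2} Every finitely generated module has finite length. In
particular, $\F[M^k]$ has finite length for all $k$.
\item\label{thm2.3} If $U$ is a simple $\F\Gamma_A$-module, then $I(A,U)$
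has a unique simple submodule $L(A,U)$.
\item\label{thm2.4} Every simple module is isomorphic to some $L(A,U)$. The
pair $(A,U)$ is unique up to isomorphism and the action of $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove \eqref{thm2.1} by induction on the degree, the zero module being
tame. Let $V$ be finitely generated of degree $d\geq0$, and let
$\sigma:V\to I$ be as in Theorem~\ref{thm1}\eqref{thm1.5}. The cokernel of
$\sigma$ is finitely generated of degree less than $d$, so it is tame. As
$I$ is tame, Proposition~\ref{prop1} applied to
\begin{displaymath}
0\to\sigma(V)\to I\to I/\sigma(V)\to0
\end{displaymath}
shows that $\sigma(V)$ is tame. Now apply the same proposition to
\begin{equation}\label{eq2}
0\to\ker\sigma\to V\to\sigma(V)\to0.
\end{equation}
Its first part shows that $\ker\sigma$ is finitely generated. Having degree
less than $d$, this kernel is tame. By the second part $V$ is tame, which
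proves \eqref{thm2.1}.

If $W$ is a submodule of a finitely generated module $V$, then $V/W$ is tame
by \eqref{thm2.1}, so $W$ is finitely generated by Proposition~\ref{prop1}.
Hence finitely generated modules are Noetherian.

We prove \eqref{thm2.2} by another induction on the degree. In view of
\eqref{eq2}, it is enough to prove the descending chain condition for a
standard module $I$ of level $d$, assuming that finitely generated modules
of smaller degree have finite length.

Let $r_0$ bound the number of maximal primes in closed sets of size $d$. The
vectors of $I$ with at most $2^{r_0}$ non-zero components have bounded
weight. By ($*$), they lie in the translates of finitely many finite
dimensional subspaces $E_1,\dots,E_m$. For a submodule $W\subset I$ let
$W^\circ$ be the submodule generated by all $W\cap E_i$. It contains every
vector of $W$ with at most $2^{r_0}$ non-zero components.

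We claim that $\deg(W/W^\circ)<d$. For $|A|>d$ we have
$\Phi_A(W/W^\circ)=0$ by exactness. Let $|A|=d$ and $w\in W$, and let $u$ be
the $A$-component of $w$. Then $y=w-u$ lies in $N_A(I)$ by
Theorem~\ref{thm1}\eqref{thm1.4}. Take $e$ as in
Theorem~\ref{thm1}\eqref{thm1.1}. The vector $ew=eu$ belongs to $W$ and has
at most $2^{r_0}$ non-zero components, so it belongs to $W^\circ$. Also
$w-ew\in N_A(W)$. Therefore $W=W^\circ+N_A(W)$, and the claim follows. As
$W$ is finitely generated, $W/W^\circ$ has finite length.

Let $W_1\supset W_2\supset\cdots$ be submodules of $I$. For each $i$ the
chain of finite dimensional spaces $W_j\cap E_i$ stabilizes. So there is $l$
such that $W_j^\circ=W_l^\circ$ for all $j\geq l$. All these $W_j$ lie
between $W_l^\circ$ and $W_l$, and $W_l/W_l^\circ$ has finite length. Hence
the chain stabilizes. This proves \eqref{thm2.2}.

Let $U$ be simple. By \eqref{thm2.2}, the module $I(A,U)$ has a simple
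submodule. Any non-zero submodule $W$ contains a vector with non-zero
$A$-component. By Theorem~\ref{thm1}\eqref{thm1.2} and \eqref{thm1.4},
$\Phi_A(W)$ is then a non-zero $\Gamma_A$-submodule of $U$, so it equals
$U$. Two different simple submodules would form a direct sum and give an
embedding of $U\oplus U$ into $U$. This proves \eqref{thm2.3}.

Finally, let $L$ be simple of degree $d$. The kernel of the map $\sigma$ for
$L$ has smaller degree, so it is zero. A standard module has a finite
filtration with quotients $I(A,U)$, where the $U$ are simple. Hence $L$
embeds into one of these quotients, and $L\cong L(A,U)$. The orbit of $A$
consists of the closed sets $B$ of size $d$ with $\Phi_B(L)\neq0$, and
$U\cong\Phi_A(L)$. This proves \eqref{thm2.4}.
\end{proof}

The restrictions of elements of $G$ to closed sets form an inverse semigroup
of partial bijections. Its idempotents are the closed sets and its maximal
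subgroups are the $\Gamma_A$. So the labels in
Theorem~\ref{thm2}\eqref{thm2.4} are of the same kind as those in Munn's
description \cite{Mu} of the simple modules of a finite inverse semigroup,
such as the rook monoid.

\section{Homogeneous structures}\label{s4}

A countable relational structure is {\em homogeneous} if every isomorphism
between its finite substructures extends to an automorphism. It has
{\em free amalgamation} if the class of its finite substructures is closed,
up to isomorphism, under gluing two members along a common substructure
without adding any relations. Its {\em generically ordered version} is the
homogeneous structure whose finite substructures are the members of this
class equipped with arbitrary linear orders.

Weak elimination of imaginaries is known for free amalgamation, see
\cite{MT}. We include a short argument which covers the other cases as well.

\begin{theorem}\label{thm3}
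\begin{enumerate}[(i)]
\item\label{thm3.1} Let $G$ be oligomorphic on $M$. Assume that, for each
finite $A\subset M$, every orbit of $G_A$ outside $A$ is infinite and
primitive. Then $G$ satisfies {\rm(D)} and {\rm(W)}.
\item\label{thm3.2} The assumption of \eqref{thm3.1} holds for the
automorphism group of every $\omega$-categorical homogeneous structure with
free amalgamation, and of its generically ordered version. It also holds for
the generic partial order and the generic tournament.
\item\label{thm3.3} If a structure $M'$ is interpretable in one of the
structures in \eqref{thm3.2}, then $\F[(M')^k]$ is an
$\mathrm{Aut}(M')$-module of finite length for all $k$ and all $\F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Under the assumption of \eqref{thm3.1} all finite sets are closed, so (D)
holds. Let $H$ be generated by $G_A$ and $G_B$, and let $S$ be a minimal
finite set with $G_S\leq H$. Suppose that $x\in S\setminus A$, and put
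$S'=S\setminus\{x\}$. Some element of $G_{A\cup S'}\leq H$ moves $x$. So
$H\cap G_{S'}$ strictly contains $G_S$. By primitivity, $G_S$ is a maximal
subgroup of $G_{S'}$. Hence $G_{S'}\leq H$, contrary to the choice of $S$.
Thus $S\subset A$, and likewise $S\subset B$. This gives
$G_{A\cap B}\leq H$ and proves \eqref{thm3.1}.

Consider a structure with free amalgamation, ordered or not, and an orbit
$O$ of $G_A$ outside $A$. Call two distinct points $y,z\in O$ {\em free} if
no relation, apart from the order, holds on a tuple from $A\cup\{y,z\}$
containing both $y$ and $z$. Homogeneity and free amalgamation give three
facts.
\begin{itemize}
\item The unordered free pairs form a single $G_A$-orbit.
\item If $C\supset A$ is finite and $y\in O\setminus C$, then the
$G_C$-orbit of $y$ contains a point $y'$ which is free from $y$. To see
this, glue two copies of $C\cup\{y\}$ along $C$.
\item For all $x,y\in O$ some $z\in O$ is free from both. To see this, glue
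$A\cup\{x,y\}$ and a copy of $A\cup\{x\}$ along $A$.
\end{itemize}
In the ordered case one extends the two given orders to the glued structure
in any way.

The second fact shows that $O$ is infinite. Let $\sim$ be a $G_A$-invariant
equivalence relation on $O$ with $x\sim y$ for some $x\neq y$. The second
fact with $C=A\cup\{x\}$ gives a free pair with $y\sim x\sim y'$. By the
first fact all free pairs are equivalent, and by the third $\sim$ has only
one class. So $O$ is primitive.

For the generic partial order the same three facts hold with ``free''
replaced by ``incomparable''. Indeed, in the smallest partial order on the
glued set, two points from different sides are comparable only if an element
of the common part lies between them. This cannot happen for two points of
the same type over the common part. For the generic tournament, $O$ is
infinite and $G_A$ is transitive on the unordered pairs of $O$, which
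implies primitivity. This proves \eqref{thm3.2}.

In \eqref{thm3.3}, the automorphism group $G$ of the interpreting structure
acts on $M'$ by automorphisms. This action is smooth and has finitely many
orbits on $(M')^k$. By Theorem~\ref{thm2}, the module $\F[(M')^k]$ has
finite length over $G$, and hence over $\mathrm{Aut}(M')$.
\end{proof}

\section{A permutation module which is not Noetherian}\label{s5}

Fix $k\geq1$, and let $J$ be the infinite set of all positive integers $j$
with $j\geq k+\ln(3j)$. In this section a {\em hypergraph} is a set together
with a family of finite subsets, called {\em edges}, whose sizes belong to
$3J$. Subsets carry the induced hypergraph structure. For a finite
hypergraph $A$ define the integer
\begin{displaymath}
\delta(A)=|A|-\frac23\sum_{e\subset A}|e|,
\end{displaymath}
where the sum is over all edges. For finite subsets of a hypergraph we have
\begin{equation}\label{eq3}
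\delta(A\cup B)+\delta(A\cap B)\leq\delta(A)+\delta(B),
\end{equation}
with equality if every edge in $A\cup B$ lies in $A$ or in $B$.

Let $\mathcal{K}$ be the class of all finite hypergraphs $A$ such that
\begin{equation}\label{eq4}
\delta(C)\geq k+\ln|C|\quad\text{for every $C\subset A$ containing an edge.}
\end{equation}
A single edge of size $3j$ has $\delta=j$, so it belongs to $\mathcal{K}$
for every $j\in J$. A set without edges has $\delta(C)=|C|$. Hence every
non-empty $C\in\mathcal{K}$ satisfies
\begin{equation}\label{eq5}
\delta(C)>\ln|C|\geq0.
\end{equation}
For a finite subset $A$ of a hypergraph $B$ we write $A\leq B$ if
$\delta(A)<\delta(C)$ for all finite $C$ with $A\subsetneq C\subset B$. By
\eqref{eq5}, we have $\varnothing\leq B$ for all $B\in\mathcal{K}$.

\begin{proposition}\label{prop2}
\begin{enumerate}[(i)]
\item\label{prop2.1} If $A\leq B$ and $C\subset B$, then $A\cap C\leq C$.
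\item\label{prop2.2} If $A\leq B\leq C$, then $A\leq C$.
\item\label{prop2.3} Let $B_1,B_2\in\mathcal{K}$ intersect in $A$, where
$A\leq B_1$ and $A\leq B_2$. Let $B=B_1\cup B_2$, with no further edges.
Then $B\in\mathcal{K}$, $B_1\leq B$ and $B_2\leq B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D$ be finite with $A\cap C\subsetneq D\subset C$. By \eqref{eq3},
\begin{displaymath}
\delta(D)-\delta(A\cap C)\geq\delta(A\cup D)-\delta(A)>0.
\end{displaymath}
This proves \eqref{prop2.1}.

In \eqref{prop2.2}, let $D$ be finite with $A\subsetneq D\subset C$. By
\eqref{prop2.1} we have $\delta(A)\leq\delta(D\cap B)\leq\delta(D)$. At
least one of the inclusions $A\subset D\cap B\subset D$ is strict, and then
so is the corresponding inequality.

In \eqref{prop2.3}, for $C\subset B$ put $C_0=C\cap A$ and $C_i=C\cap B_i$
for $i=1,2$. Then
\begin{displaymath}
\delta(C)=\delta(C_1)+\delta(C_2)-\delta(C_0),
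\end{displaymath}
and $C_0\leq C_i$ by \eqref{prop2.1}. Hence $\delta(C)\geq\delta(C_i)+1$
whenever $C\neq C_i$. In particular, $B_i\leq B$.

It remains to check \eqref{eq4}. We may assume that $C$ differs from $C_1$
and $C_2$. If both $C_1$ and $C_2$ contain an edge, let $C_i$ be the larger
one. Then $|C|\leq2|C_i|$, and so
\begin{displaymath}
\delta(C)\geq k+\ln|C_i|+1\geq k+\ln|C|.
\end{displaymath}
If only one of them contains an edge, say $C_1$, then
\begin{displaymath}
\delta(C)=\delta(C_1)+|C\setminus C_1|
\geq k+\ln|C_1|+|C\setminus C_1|\geq k+\ln|C|.\qedhere
\end{displaymath}
\end{proof}

The class $\mathcal{K}$ has countably many isomorphism types. Using
Proposition~\ref{prop2}, we can therefore build a chain
$A_1\leq A_2\leq\cdots$ in $\mathcal{K}$ with the following property:
whenever $A\leq A_i$ and $A\leq B\in\mathcal{K}$, there is an isomorphism
over $A$ from $B$ onto some $B'\leq A_l$. Let $M$ be the union of the chain.
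All finite subsets of $M$ belong to $\mathcal{K}$, and $A_i\leq M$ for all
$i$. Taking $A=\varnothing$ shows that every member of $\mathcal{K}$ embeds
into $M$. By the usual back-and-forth argument (see \cite{Ev1}), every
isomorphism between finite sets $A,A'\leq M$ extends to an automorphism of
$M$. Put $G=\mathrm{Aut}(M)$.

\begin{theorem}\label{thm4}
Let $\F$ be any field.
\begin{enumerate}[(i)]
\item\label{thm4.1} The group $G$ is oligomorphic and $k$-transitive on $M$.
\item\label{thm4.2} The vectors $v_e=\sum_{x\in e}x\in\F[M]$, where $e$ runs
over all edges, are linearly independent.
\item\label{thm4.3} The module $\F[M]$ contains an infinite direct sum of
non-zero submodules. In particular, it is neither Noetherian nor Artinian.
\item\label{thm4.4} There is an oligomorphic group for which all finite sets
are closed and whose natural permutation module is neither Noetherian nor
Artinian.
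\end{enumerate}
\end{theorem}

\begin{proof}
Let $X\subset M$ be a non-empty set with at most $n$ elements. Consider the
finite sets $A\supset X$ with the least possible value of $\delta(A)$. This
value is at most $\delta(X)\leq n$, so $|A|\leq\exp(n)$ by \eqref{eq5}. A
largest such set satisfies $A\leq M$. Up to isomorphism, there are only
finitely many hypergraphs of size at most $\exp(n)$ with a distinguished
$n$-tuple. Hence $G$ has finitely many orbits on $M^n$.

A $k$-element set $A$ contains no edge, so $\delta(A)=k$. Every finite
$C\supsetneq A$ has $\delta(C)>k$, either by \eqref{eq4} or because
$\delta(C)=|C|$. Thus $A\leq M$, and every bijection between $k$-element
sets extends to an automorphism. This proves \eqref{thm4.1}.

Suppose that $\sum_{e\in\mathcal{E}}\lambda_ev_e=0$, where $\mathcal{E}$ is
a finite non-empty set of edges and all $\lambda_e$ are non-zero. Let $C$ be
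the union of these edges. Each point of $C$ must lie in at least two of
them, so $\sum_{e\in\mathcal{E}}|e|\geq2|C|$. Then
\begin{displaymath}
\delta(C)\leq|C|-\frac43|C|<0,
\end{displaymath}
which contradicts \eqref{eq5}. This proves \eqref{thm4.2}.

For $j\in J$ let $W_j$ be the span of all $v_e$ with $|e|=3j$. It is a
submodule, and it is non-zero because a single edge of size $3j$ embeds into
$M$. By \eqref{thm4.2} the sum of all $W_j$ is direct, which gives
\eqref{thm4.3}.

Finally, the wreath product $\Sym(\mathbb{N})\wr G$ is oligomorphic on
$M\times\mathbb{N}$. All finite sets are closed for this action, since the
fibres over the points of $M$ are infinite. The module
$\F[M\times\mathbb{N}]$ has $\F[M]$ as a quotient, and \eqref{thm4.4}
follows from \eqref{thm4.3}.
\end{proof}

Theorem~\ref{thm4}\eqref{thm4.4} shows that (W) cannot be omitted from
Theorem~\ref{thm2}. For the general linear group mentioned in
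Section~\ref{s1}, condition (W) holds and the closed sets are the finite
subspaces. So (D) cannot be omitted either, nor weakened to modularity.

\end{document}
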